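\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\List}{\mathcal{L}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\defeq}{\triangleq}

\title{Exact Maximum-Likelihood Decoding of Asymptotically Good\\
       Large-Alphabet Codes in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that there are asymptotically good codes for which
maximum-likelihood decoding is easy in the worst case. For every length $n$
and every dimension $k<n$ we exhibit an explicit MDS code, with symbols of
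$O(n^2\log n)$ bits, and a deterministic polynomial-time algorithm that finds
a nearest codeword for every received word. The codes are folded Reed--Solomon
codes. For ordinary Reed--Solomon codes with symbols of polynomial length, the
same task is NP-hard.

The decoder may be given an arbitrary reliability for each position. It also
computes a-posteriori probabilities exactly and samples exactly from the
a-posteriori distribution. All of this rests on listing the codewords that
agree with the received word in at least $k+1$ positions. We relax this list
to an affine space of small dimension and remove the spurious candidates by
uncrossing an arrangement of affine subspaces.

We also delimit the result. With two candidate symbols per position, decoding
the same kind of code becomes NP-hard, and any method that goes through a
short list needs an exponentially large alphabet. The question for binary
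codes remains open.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Maximum-likelihood decoding (MLD) is the benchmark against which other
decoders are measured. On a symmetric channel it asks for a codeword that is
nearest to the received word in Hamming distance. Berlekamp, McEliece, and van
Tilborg~\cite{BMT} proved that this is NP-hard for linear codes in general,
and Bruck and Naor~\cite{BN} proved that it stays hard if the code may be
preprocessed. Such theorems do not prevent a well-chosen family of codes from
being both powerful and easy to decode exactly.

The classical families with efficient MLD are, however, weak. Dynamic
programming handles codes with small trellises~\cite{BCJR}, but asymptotically
good codes do not have small trellises~\cite{LV}. Cycle-free Tanner graphs
support only poor codes~\cite{ETV}. Matching and matroid decomposition methods
handle cycle codes and their relatives, which are not asymptotically good
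either~\cite{Kashyap}. For good codes one has decoders that are exact on some
inputs only. A linear programming decoder, for instance, recognizes when it
has found the maximum-likelihood codeword, but it may return a fractional
point instead~\cite{FWK}.

Guruswami and Vardy~\cite[Sec.~1]{GV} singled out both sides of this state of
affairs: no useful nontrivial family was known to have polynomial-time MLD,
and none was known to be NP-hard to decode. They resolved the second problem
by proving NP-hardness for Reed--Solomon codes. In their formulation a symbol
is a string whose length is polynomial in the block length, and time is
measured in the number of input bits.

In this paper we resolve the first problem in the same formulation. We show
that folded Reed--Solomon codes of length $n$ with folding parameter $(n+1)^2$
have a deterministic polynomial-time maximum-likelihood decoder. These codes
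meet the Singleton bound, so a code of rate $R$ has relative distance larger
than $1-R$. No assumption is made about the received word. As far as we know,
this had not been stated for any asymptotically good family.

Folded Reed--Solomon codes~\cite{Kra} were shown by Guruswami and
Rudra~\cite{GR} to be list decodable up to relative radius $1-R-\varepsilon$.
Later work brought a linear-algebraic decoder~\cite{Vadhan,GW}, the subspace
design property~\cite{GK}, and small lists~\cite{KRSW,Sri,CZ}. The closest
earlier result is due to Ashvinkumar, Habib, and Srivastava~\cite{AHS}, who
gave a randomized list decoder whose running time is polynomial in
$1/\varepsilon$. Our starting observation is that, for an MDS code, nothing
is left to be decoded once $\varepsilon$ drops to $1/n$. Together with this
observation, the algorithm of~\cite{AHS} would already give a randomized
nearest-codeword decoder with a small probability of failure. We give a
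deterministic decoder, based on a different pruning step, and we extend it to
reliabilities and to exact probabilistic inference.

The paper is organized as follows. Sec.~\ref{sec:example} illustrates the two
ideas behind the decoder and Sec.~\ref{sec:notation} fixes notation. The codes
are introduced in Sec.~\ref{sec:codes}, the channels in
Sec.~\ref{sec:channels}, and uncrossing in Sec.~\ref{sec:uncrossing}.
Sec.~\ref{sec:decoding} contains the main results. Their limits are the topic
of Sec.~\ref{sec:limits}, and Sec.~\ref{sec:relationship} compares them with
other decoders. Sec.~\ref{sec:conclusions} lists some open problems. The
longer proofs are collected in the appendix.

\subsection{Motivating Example}
\label{sec:example}

Consider an MDS code of dimension $k$. Whatever word $\vy$ is received, any
$k$ of its symbols can be completed to a codeword. There are typically
exponentially many codewords of this kind, but all of them are known
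implicitly. The only codewords that can do better agree with $\vy$ in at
least $k+1$ positions. If we can list those, we can decode.

For our codes they will lie in an affine space of small dimension. Inside this
space, the condition of agreeing with $\vy$ in position $i$ cuts out an affine
subspace, and we are looking for the points that lie in at least $k+1$ of
these subspaces.

Here is a toy instance of this geometric problem, with $k+1=3$. In the plane
$\F_q^2$, take the five lines and two points
\[
  x_1=0,\quad x_2=0,\quad x_1=1,\quad x_2=1,\quad x_1=x_2,
  \qquad (1,0),\quad (0,1).
\]
Their dimensions add up to $5$, which is less than three times the dimension
of the plane. Replace the first two lines by the plane that they span and the
point $(0,0)$ in which they meet. Replace the next two lines by the plane and
the point $(1,1)$. The sum of the dimensions is still $5$, and no point lies
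in fewer members than before. Now any two members are nested or disjoint, so
that they can be arranged in levels:
\begin{center}
\begin{tabular}{c|l|c}
level & members & total dimension\\ \hline
1 & the plane & 2\\
2 & the plane & 2\\
3 & the line $x_1=x_2$, \ $(1,0)$, \ $(0,1)$ & 1\\
4 & $(0,0)$, \ $(1,1)$ & 0
\end{tabular}
\end{center}
A point that lies in three members lies in a member of each of the first three
levels. It therefore suffices to continue the search in level $3$, whose total
dimension is smaller than that of the plane. One more step of the same kind,
inside the line $x_1=x_2$, finds $(0,0)$ and $(1,1)$.

The point of the example is that the search branches, while the \emph{sum} of
the dimensions of the branches decreases. This keeps the whole search tree
small.

\subsection{Notation}
\label{sec:notation}

We write $[n]\defeq\{1,\ldots,n\}$. For a statement $P$, the number $[P]$ is
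$1$ if $P$ holds and $0$ otherwise. Vectors are row vectors. A \emph{flat} is
a non-empty affine subspace of a vector space over $\F_q$. Its
\emph{direction space} consists of the differences of its points. The affine
hull of two flats $F$ and $F'$ is denoted by $F\vee F'$. If they intersect,
then
\begin{equation}
  \dim(F\vee F')+\dim(F\cap F')=\dim F+\dim F'.
  \label{eq:modular}
\end{equation}
Given numbers $\lambda_1,\ldots,\lambda_n$ and a set $B\subseteq[n]$, we put
\[
  \lambda^B\defeq\prod_{i\in B}\lambda_i,
  \qquad
  e_j(B)\defeq\sum_{S\subseteq B,\ |S|=j}\lambda^S .
\]
The numbers $e_j(B)$ are the coefficients of $\prod_{i\in B}(1+\lambda_iX)$,
so they are easy to compute. Polynomial time always refers to the number of
bits in the input.

\section{Folded Reed--Solomon Codes}
\label{sec:codes}

Throughout the paper we fix integers $1\le k<n$ and $s$, and a prime power
$q$, with
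\begin{equation}
  s\ge 4(k+1)(n-k),\qquad q>ns .
  \label{eq:parameters}
\end{equation}
The choice $s=(n+1)^2$ is admissible for every $k$. We let $\gamma$ be a
generator of the multiplicative group of $\F_q$, and we put
$m\defeq2(n-k)$, so that $s\ge2(k+1)m$.

\begin{Definition}[\cite{Kra,GR}]
\label{def:code}
For $i\in[n]$ and $0\le\ell<s$ let
$\alpha_{i,\ell}\defeq\gamma^{(i-1)s+\ell}$. The folded Reed--Solomon code
$\C$ has the alphabet $\Sigma\defeq\F_q^s$, of size $Q\defeq q^s$. Its
codewords are the words $\vc=(c_1,\ldots,c_n)\in\Sigma^n$ with
\[
  c_i=\bigl(f(\alpha_{i,0}),\ldots,f(\alpha_{i,s-1})\bigr),\qquad i\in[n],
\]
where $f\in\F_q[X]$ has degree less than $ks$.
\end{Definition}

The $ns$ points $\alpha_{i,\ell}$ are distinct. By Lagrange interpolation, any
$k$ symbols can be prescribed arbitrarily, and they determine the codeword.
Hence $\C$ is an $\F_q$-linear MDS code with $Q^k$ codewords and minimum
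distance $n-k+1$. We identify a codeword with its polynomial, and we let $H_i$
be the subspace of codewords with $c_i=0$.

\begin{Definition}
\label{def:list}
For $\vy\in\Sigma^n$ and $\vc\in\C$, let
$A(\vc,\vy)\defeq\{i\in[n]\mid c_i=y_i\}$. The \emph{excess list} of $\vy$ is
\[
  \List(\vy)\defeq\bigl\{\vc\in\C \bigm| |A(\vc,\vy)|\ge k+1\bigr\}.
\]
\end{Definition}

We need two properties of $\C$. The first is the linear-algebraic decoder of
Vadhan~\cite{Vadhan} and of Guruswami and Wang~\cite{GW}. The second is the
subspace design theorem of Guruswami and Kopparty~\cite{GK}. Because we use
both within one symbol of the Singleton bound, we include their proofs with
our parameters.

\begin{Lemma}
\label{lem:relaxation}
Given $\vy\in\Sigma^n$, one can use $O((ns)^3)$ field operations either to
certify that $\List(\vy)$ is empty or to find a flat $W\subseteq\C$ with
$\List(\vy)\subseteq W$ and $\dim W\le m-1$.
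\end{Lemma}

\begin{proof}
See Sec.~\ref{app:relaxation}.
\end{proof}

\begin{Lemma}
\label{lem:design}
Every subspace $U\subseteq\C$ with $1\le\dim U\le m$ satisfies
\[
  \sum_{i\in[n]}\dim(U\cap H_i)<(k+1)\dim U .
\]
\end{Lemma}

\begin{proof}
See Sec.~\ref{app:design}.
\end{proof}

The flat $W$ may have exponentially many points, so it cannot be searched
exhaustively.

\section{Channels and Maximum-Likelihood Decoding}
\label{sec:channels}

We assume that all codewords are equally likely to be sent. The receiver
obtains a word $\vy\in\Sigma^n$ together with rational \emph{reliabilities}
$\lambda_1,\ldots,\lambda_n\ge0$.

\begin{Definition}
\label{def:likelihood}
The likelihood of $\vc\in\C$ and the partition function are
\[
  w(\vc)\defeq\prod_{i\in[n]}\bigl(1+\lambda_i[c_i=y_i]\bigr),
  \qquad
  Z\defeq\sum_{\vc\in\C}w(\vc).
\]
MLD is the task of finding a codeword that maximizes $w$. The a-posteriori
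probability of $\vc$ is $w(\vc)/Z$.
\end{Definition}

\begin{Example}
Suppose that the $i$-th symbol is replaced, with probability
$p_i\in(0,1-1/Q]$, by a uniformly chosen different symbol, independently for
different $i$. Up to a factor that does not depend on $\vc$, the probability
of receiving $\vy$ is $w(\vc)$ with $1+\lambda_i=(1-p_i)(Q-1)/p_i$. If all
$\lambda_i$ are equal and positive, MLD is the nearest-codeword problem. An
erasure in position $i$ is described by $\lambda_i=0$ and an arbitrary $y_i$.
\end{Example}

\begin{Lemma}
\label{lem:reduction}
Let $K$ be a set of $k$ positions with the largest reliabilities, and let
$\vc^{(0)}$ be the codeword that agrees with $\vy$ on $K$. Then the maximum of
$w$ over $\C$ is attained in $\List(\vy)\cup\{\vc^{(0)}\}$.
\end{Lemma}

\begin{proof}
If $\vc\notin\List(\vy)$, then $w(\vc)$ is a product of at most $k$ of the
numbers $1+\lambda_i\ge1$. Therefore
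$w(\vc)\le\prod_{i\in K}(1+\lambda_i)\le w(\vc^{(0)})$.
\end{proof}

\section{Uncrossing an Arrangement of Flats}
\label{sec:uncrossing}

This section does not refer to codes. Uncrossing is a standard technique for
families of sets in combinatorial optimization, see e.g.~\cite{Schrijver}. We
apply it to flats, with~\eqref{eq:modular} in the role of the identity for
cardinalities of unions and intersections.

\begin{Definition}
An \emph{arrangement} is a finite sequence of flats, with repetitions allowed.
The \emph{multiplicity} of a point is the number of members that contain it.
Two flats \emph{cross} if they intersect and neither contains the other.
\emph{Uncrossing} two crossing members $F$, $F'$ means replacing them by
$F\vee F'$ and $F\cap F'$.
\end{Definition}

\begin{Lemma}
\label{lem:uncrossing}
Let $F$ be a flat of dimension $\rho\ge1$, let $t$ be a positive integer, and
let $F_1,\ldots,F_N\subseteq F$ be an arrangement with
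\[
  \sum_{j\in[N]}\dim F_j<t\rho .
\]
After at most $N\rho^2$ uncrossing steps one obtains a collection
$\mathcal G$ of at most $N$ pairwise disjoint flats in $F$ such that
\begin{enumerate}
\item every point of multiplicity at least $t$ lies in a member of
  $\mathcal G$;
\item $\sum_{G\in\mathcal G}\dim G\le\rho-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
See Sec.~\ref{app:uncrossing}.
\end{proof}

\section{Exact Decoding and Exact Inference}
\label{sec:decoding}

We now combine the preceding lemmas. Fix the received word $\vy$.

\begin{Definition}
\label{def:prune}
For a flat $F\subseteq\C$ of dimension at most $m-1$, the procedure
$\textsc{Prune}(F)$ does the following.
\begin{itemize}
\item If $F$ is a single codeword, output it if it agrees with $\vy$ in at
  least $k+1$ positions, and stop.
\item Otherwise, form the arrangement of the non-empty sets among
  $\{\vc\in F\mid c_i=y_i\}$, $i\in[n]$. Apply Lemma~\ref{lem:uncrossing} to
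  it with $t=k+1$, and call $\textsc{Prune}(G)$ for every $G\in\mathcal G$.
\end{itemize}
\end{Definition}

\begin{Proposition}
\label{prop:list}
Assume~\eqref{eq:parameters}. For every $\vy\in\Sigma^n$, the excess list has
at most $2n(n-k)$ elements. It can be computed deterministically with
$O((ns)^3+n^9)$ field operations.
\end{Proposition}

\begin{proof}
See Sec.~\ref{app:list}.
\end{proof}

The next proposition is the main result of the paper.

\begin{Proposition}
\label{prop:mld}
Assume~\eqref{eq:parameters}. There is a deterministic polynomial-time
algorithm that, for every received word and all reliabilities, outputs a
maximum-likelihood codeword of $\C$.
\end{Proposition}

\begin{proof}
Compute $\List(\vy)$ by Prop.~\ref{prop:list} and $\vc^{(0)}$ by
interpolation. Compare their likelihoods in exact rational arithmetic and
output the best one. By Lemma~\ref{lem:reduction} it is optimal.
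\end{proof}

\begin{Corollary}
\label{cor:good}
For every rational $R\in(0,1)$ there is a family of $\F_2$-linear codes, one
for each sufficiently large length $n$, with rate at least $R$, relative
distance larger than $1-R$, and symbols of $O(n^2\log n)$ bits. These codes
can be constructed, encoded, and decoded to a nearest codeword in
deterministic time polynomial in $n$.
\end{Corollary}

\begin{proof}
Take $k=\lceil Rn\rceil$ and $s=(n+1)^2$, and let $q$ be the smallest power of
two that exceeds $ns$. Since $q=O(n^3)$, the field and $\gamma$ can be found
by exhaustive search. The distance is $n-k+1>(1-R)n$. Now apply
Prop.~\ref{prop:mld} with $\lambda_1=\cdots=\lambda_n=1$.
\end{proof}

The excess list determines more than the best codeword. The remaining
codewords can be summed over in closed form, by the counting argument that
also underlies the weight distributions of MDS codes and their
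cosets~\cite{MS,Bonneau}.

\begin{Proposition}
\label{prop:inference}
Assume~\eqref{eq:parameters}. For every received word and all reliabilities,
\begin{equation}
  Z=\sum_{j=0}^{k}e_j([n])\,Q^{k-j}
    +\sum_{\vc\in\List(\vy)}\ \sum_{j>k}e_j\bigl(A(\vc,\vy)\bigr).
  \label{eq:Z}
\end{equation}
The following can be computed exactly in deterministic polynomial time:
\begin{enumerate}
\item the partition function $Z$;
\item for any given $T\subseteq[n]$ and $\vx\in\Sigma^T$, the a-posteriori
  probability that the transmitted codeword equals $\vx$ on $T$;
\item the number of codewords at each Hamming distance from $\vy$.
\end{enumerate}
Moreover, one can sample exactly from the a-posteriori distribution in
expected polynomial time.
\end{Proposition}

\begin{proof}
See Sec.~\ref{app:inference}.
\end{proof}

\section{Limits of the Result}
\label{sec:limits}

The channels of Sec.~\ref{sec:channels} favor one symbol in each position.
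This restriction cannot be dropped.

\begin{Proposition}
\label{prop:hard}
Let $n=2k$ and $s=(n+1)^2$, and let $q$ be the smallest prime that exceeds
$ns$. Given $k$ and sets $Y_1,\ldots,Y_n\subseteq\Sigma$ with at most two
elements each, it is NP-hard to find a codeword of $\C$ that maximizes
$\prod_{i\in[n]}(1+[c_i\in Y_i])$.
\end{Proposition}

\begin{proof}
See Sec.~\ref{app:hard}.
\end{proof}

If every $Y_i$ has at most one element, this problem is solved by
Prop.~\ref{prop:mld}. The threshold therefore lies exactly between one and two
candidates per position.

The large alphabet is also needed for our method.

\begin{Lemma}
\label{lem:alphabet}
Consider any code with $Q^k$ codewords of length $n>k$ over an alphabet of
size $Q\ge n$. If all of its excess lists have at most $L$ elements, then
$Q\ge\binom{n}{k+1}/(\mathrm{e}L)$.
\end{Lemma}

\begin{proof}
For a uniformly random $\vy$, the expected number of codewords that agree with
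$\vy$ in exactly $k+1$ positions is
\[
  Q^k\binom{n}{k+1}Q^{-(k+1)}\Bigl(1-\frac1Q\Bigr)^{n-k-1}
  \ge\frac{1}{\mathrm{e}Q}\binom{n}{k+1}. \qedhere
\]
\end{proof}

At a fixed rate, excess lists of polynomial size thus require symbols of
$\Omega(n)$ bits. Our symbols have $O(n^2\log n)$ bits.

\section{Relationship to Other Decoders}
\label{sec:relationship}

\subsection{List Decoding up to Capacity}

A list decoder for the radius $1-R-\varepsilon$ solves MLD only for received
words that have a codeword within this radius. Exactness for all words needs
$\varepsilon$ of order $1/n$. The running times in~\cite{GR,GW,KRSW} are
exponential in $1/\varepsilon$ and are of no use there. The recent decoder for
ordinary Reed--Solomon codes~\cite{BCPZZ} likewise concerns a constant gap.

The pruning steps of~\cite{KRSW,AHS} intersect $W$ with the conditions
$c_i=y_i$ for randomly chosen positions $i$. Trying all of these choices
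instead would enter the same codeword along many branches.
Lemma~\ref{lem:uncrossing} replaces the overlapping branches by disjoint ones
of smaller total dimension.

\subsection{Interleaved Codes}

For interleaved MDS codes, the decoder of Metzner and Kapturowski~\cite{MK}
corrects up to $n-k-1$ errors if the error symbols are linearly independent.
This is the radius of the excess list, but the guarantee does not cover all
received words. It cannot be expected to: a received word that is zero outside
one row poses the nearest-codeword problem for the underlying code.

\section{Conclusions}
\label{sec:conclusions}

We have seen that optimal distance is compatible with exact worst-case
decoding and exact inference in polynomial time. Folded Reed--Solomon codes
with quadratic folding have both properties. The proof isolates the few
codewords that beat interpolation, and it finds them by a linear relaxation
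followed by uncrossing.

Three questions remain. First, is there an asymptotically good family over a
fixed alphabet, in particular a binary one, with a polynomial-time
nearest-codeword decoder? By Lemma~\ref{lem:alphabet}, this would need a
different method. Secondly, our codes are linear over $\F_q$, but not over a
field of size $Q$. Can the same result be obtained for codes that are linear
over their full alphabet? Thirdly, can the symbol length be reduced to
$O(n)$ bits?

\appendix

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:relaxation}}
\label{app:relaxation}

Write $y_i=(y_{i,0},\ldots,y_{i,s-1})$ and put
\[
  b\defeq s-m+1,\qquad d\defeq(k+1)b-ks+1=s-(k+1)(m-1)+1 .
\]
Since $s\ge2(k+1)m$ and $m\ge2$, we have $s/2<d\le s$. We look for polynomials
$P_0,\ldots,P_m$, not all zero, with $\deg P_0<(k+1)b$ and $\deg P_j<d$ for
$j\ge1$, such that
\begin{equation}
  P_0(\alpha_{i,\ell})+\sum_{j=1}^{m}P_j(\alpha_{i,\ell})\,y_{i,\ell+j-1}=0
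  \qquad(i\in[n],\ 0\le\ell<b).
  \label{eq:interpolation}
\end{equation}
These are $nb$ homogeneous linear equations. The number of unknown
coefficients is
\[
  md+(k+1)b>(n-k)s+(k+1)b>nb ,
\]
so a non-zero solution exists. In it, $P_1,\ldots,P_m$ are not all zero.
Otherwise $P_0$ would have $nb\ge(k+1)b$ roots and would vanish as well.

Let $W$ be the set of polynomials $f$ of degree less than $ks$ for which
\begin{equation}
  P_0(X)+\sum_{j=1}^{m}P_j(X)\,f(\gamma^{j-1}X)=0 .
  \label{eq:functional}
\end{equation}
This set is empty or a flat. For any $f$ of degree less than $ks$, the
left-hand side of~\eqref{eq:functional} has degree less than
$d+ks-1=(k+1)b$. If the codeword of $f$ agrees with $\vy$ in position $i$,
then by~\eqref{eq:interpolation} the left-hand side vanishes at the $b$ points
$\alpha_{i,0},\ldots,\alpha_{i,b-1}$. Agreement in $k+1$ positions therefore
forces it to be the zero polynomial. Hence $\List(\vy)\subseteq W$.

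To bound the dimension, let $X^a$ be the lowest power that occurs in any of
$P_1,\ldots,P_m$, and let $\beta_j$ be its coefficient in $P_j$. The
polynomial $B(Y)\defeq\sum_{j=1}^m\beta_jY^{j-1}$ is non-zero. Let $g\ne0$ lie
in the direction space of $W$, so that $\sum_{j=1}^mP_j(X)g(\gamma^{j-1}X)=0$,
and let $g_hX^h$ be the lowest term of $g$. Comparing coefficients of
$X^{a+h}$ gives $g_hB(\gamma^h)=0$. The elements $\gamma^h$, $0\le h<ks$, are
distinct, so there are at most $m-1$ possible values of $h$. A space of
polynomials has a basis whose lowest terms have distinct exponents. It follows
that $\dim W\le m-1$.

Both~\eqref{eq:interpolation} and~\eqref{eq:functional} are linear systems
with $O(ns)$ equations and unknowns. Gaussian elimination solves them with
$O((ns)^3)$ operations.

\subsection{Proof of Lemma~\ref{lem:design}}
\label{app:design}

Let $\rho\defeq\dim U$. Choose a basis $f_1,\ldots,f_\rho$ of $U$ with
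distinct degrees $d_1,\ldots,d_\rho<ks$, and consider
\[
  D(X)\defeq\det\bigl(f_a(\gamma^{j}X)\bigr)_{0\le j<\rho,\ a\in[\rho]} .
\]
The degree of $D$ is at most $d_1+\cdots+d_\rho\le\rho(ks-1)$. The coefficient
of $X^{d_1+\cdots+d_\rho}$ is the product of the leading coefficients of the
$f_a$ and the Vandermonde determinant of the distinct elements $\gamma^{d_a}$.
Hence $D\ne0$. A change of basis multiplies $D$ by a non-zero constant.

Fix $i$ and let $u_i\defeq\dim(U\cap H_i)$. Pass to a basis whose first $u_i$
members lie in $H_i$. For $0\le\ell\le s-\rho$, the first $u_i$ columns of the
matrix vanish at $X=\alpha_{i,\ell}$. So $D$ is divisible by
$(X-\alpha_{i,\ell})^{u_i}$. Counting roots with multiplicity yields
\[
  (s-\rho+1)\sum_{i\in[n]}u_i\le\rho(ks-1).
\]
Finally, $(k+1)(\rho-1)\le(k+1)m\le s$ implies $ks-1<(k+1)(s-\rho+1)$. Thus
$\sum_iu_i<(k+1)\rho$.

\subsection{Proof of Lemma~\ref{lem:uncrossing}}
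\label{app:uncrossing}

Uncross members of the arrangement for as long as some pair crosses. Consider
one such step, applied to flats $E$ and $E'$. The two new flats lie in $F$,
and by~\eqref{eq:modular} the sum of the dimensions is unchanged. No
multiplicity decreases, because every point $x$ satisfies
\[
  [x\in E]+[x\in E']\le[x\in E\vee E']+[x\in E\cap E'] .
\]
Since $E$ and $E'$ cross, $\dim(E\cap E')$ is smaller than both $\dim E$ and
$\dim E'$. Together with~\eqref{eq:modular}, this shows that the sum of the
squared dimensions increases strictly. That sum is an integer between $0$ and
$N\rho^2$, so the process stops after at most $N\rho^2$ steps.

Number the final members $E_1,\ldots,E_N$ in order of non-increasing
dimension. Any two of them are nested or disjoint. Define the \emph{level} of
$E_j$ to be the number of indices $j'\le j$ with $E_{j'}\supseteq E_j$.

Let $x$ be a point, and let $j_1<\cdots<j_\mu$ be the indices of the members
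that contain it. These members intersect, so
$E_{j_1}\supseteq\cdots\supseteq E_{j_\mu}$. Every member that contains
$E_{j_h}$ contains $x$, so the level of $E_{j_h}$ is exactly $h$. In other
words, $x$ lies in exactly one member of each of the levels $1,\ldots,\mu$,
and in no other member. Two conclusions follow. Members of the same level are
disjoint, and each of the levels $1,\ldots,t$ covers all points whose original
multiplicity is at least $t$.

The total dimension of all members is less than $t\rho$. Hence one of the
levels $1,\ldots,t$ has total dimension at most $\rho-1$. Let $\mathcal G$ be
this level, which may be empty.

\subsection{Proof of Proposition~\ref{prop:list}}
\label{app:list}

Apply Lemma~\ref{lem:relaxation}. If it returns a flat $W$, call
$\textsc{Prune}(W)$.

We first check that the procedure is well defined. Let $F\subseteq W$ be a
flat of dimension $\rho\ge1$ with direction space $U$. If
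$\{\vc\in F\mid c_i=y_i\}$ is non-empty, then it is a flat with direction
space $U\cap H_i$. By Lemma~\ref{lem:design}, the dimensions of these flats
add up to less than $(k+1)\rho$. So Lemma~\ref{lem:uncrossing} applies with
$t=k+1$.

The multiplicity of a codeword $\vc\in F$ in this arrangement is
$|A(\vc,\vy)|$. Therefore every element of $\List(\vy)\cap F$ lies in exactly
one $G\in\mathcal G$. All these $G$ have smaller dimension than $F$. By
induction on the dimension, $\textsc{Prune}(F)$ outputs precisely
$\List(\vy)\cap F$.

Let $\nu(F)$ be the number of calls on flats of positive dimension that are
made during $\textsc{Prune}(F)$, including the initial call. Then $\nu(F)=0$
if $F$ is a point. Otherwise, by induction,
\[
  \nu(F)=1+\sum_{G\in\mathcal G}\nu(G)
  \le1+\sum_{G\in\mathcal G}\dim G\le\dim F .
\]
So there are at most $m-1$ such calls in total. Each of them makes at most $n$
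further calls. The number of calls on single points, and hence the size of
$\List(\vy)$, is at most $\max\{1,n(m-1)\}\le2n(n-k)$.

It remains to count operations. Parametrize $W$ by $\F_q^{\dim W}$, where
$\dim W<2n$, and reduce each condition $c_i=y_i$ to at most $2n$ affine
equations in the parameters. This takes $O((ns)^3)$ operations. Afterwards,
the intersection or affine hull of two flats, or a test for containment, costs
$O(n^3)$ operations. A call on a flat of positive dimension makes $O(n^3)$
uncrossing steps, and each step inspects $O(n^2)$ pairs. Such a call therefore
costs $O(n^8)$ operations, and all of them together cost $O(n^9)$. Testing the
$O(n^2)$ remaining points and converting them back to codewords takes
$O(n^5+n^4s)$ operations, which is within the stated bound.

\subsection{Proof of Proposition~\ref{prop:inference}}
\label{app:inference}

Expanding the product in Def.~\ref{def:likelihood} gives
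\begin{equation}
  w(\vc)=\sum_{S\subseteq A(\vc,\vy)}\lambda^S .
  \label{eq:expansion}
\end{equation}
We sum over $\vc$ and exchange the order of summation. A set $S$ with
$|S|\le k$ is contained in $A(\vc,\vy)$ for exactly $Q^{k-|S|}$ codewords,
because $\C$ is MDS. A set $S$ with $|S|>k$ can be contained in $A(\vc,\vy)$
only if $\vc\in\List(\vy)$. This proves~\eqref{eq:Z}. The formula has
polynomially many terms, each of polynomial bit length, so the first claim
follows from Prop.~\ref{prop:list}.

For the second claim, let $\vy'$ equal $\vx$ on $T$ and $\vy$ elsewhere. Put
$\kappa\defeq k-|T|$. We expand only the factors outside $T$ and apply the
same count to the sets $S\cup T$ and the word $\vy'$. The sum of $w(\vc)$ over
the codewords that equal $\vx$ on $T$ is then
\[
  \prod_{i\in T}\bigl(1+\lambda_i[x_i=y_i]\bigr)\cdot
  \Biggl(\,\sum_{0\le j\le\kappa}e_j([n]\setminus T)\,Q^{\kappa-j}
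  +\sum_{\substack{\vc\in\List(\vy')\\ T\subseteq A(\vc,\vy')}}\
   \sum_{\substack{j\ge0\\ j>\kappa}}
   e_j\bigl(A(\vc,\vy')\setminus T\bigr)\Biggr).
\]
This is computable from $\List(\vy')$, and dividing by $Z$ gives the desired
probability.

For the third claim, note that~\eqref{eq:Z} is a polynomial identity in the
reliabilities. Substituting $\lambda_i=z-1$ for all $i$ gives
\[
  \sum_{\vc\in\C}z^{|A(\vc,\vy)|}
  =\sum_{j=0}^{k}\binom nj Q^{k-j}(z-1)^j
  +\sum_{\vc\in\List(\vy)}\ \sum_{j>k}\binom{|A(\vc,\vy)|}{j}(z-1)^j .
\]
The coefficient of $z^{n-h}$ is the number of codewords at distance $h$ from
$\vy$.

Finally, by~\eqref{eq:expansion} it suffices to sample a pair $(\vc,S)$ with
$S\subseteq A(\vc,\vy)$, with probability $\lambda^S/Z$, and to output $\vc$.
Choose one term of~\eqref{eq:Z} with probability proportional to its value. If
the term belongs to some $\vc\in\List(\vy)$, output this codeword. If it is
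$e_j([n])Q^{k-j}$, choose a set $S$ of size $j$ with probability
$\lambda^S/e_j([n])$. This can be done one position at a time, using
\[
  e_j(B)=e_j(B\setminus\{i\})+\lambda_i\,e_{j-1}(B\setminus\{i\}),
  \qquad i\in B .
\]
Then copy $\vy$ on $S$, fill $k-j$ further positions with uniformly random
symbols, and interpolate. The result is uniform among the codewords that agree
with $\vy$ on $S$, as required. All probabilities involved are rational
numbers of polynomial bit length. They can be realized exactly with fair coins
in expected polynomial time.

\subsection{Proof of Proposition~\ref{prop:hard}}
\label{app:hard}

We reduce from the NP-complete problem of exact cover by $3$-sets~\cite{GJ}.
An instance consists of $3$-element sets $B_1,\ldots,B_k\subseteq[u]$, and the
question is whether some of them partition $[u]$. We may assume that
$u\le3k\le s$. Let $a_i\in\F_q^s$ be the indicator vector of $B_i$, and let
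$a\in\F_q^s$ be the indicator vector of $[u]$.

The first $k$ symbols of a codeword can be chosen freely and determine the
others linearly. Hence there are efficiently computable $s\times s$ matrices
$M_i$ with
\[
  c_{k+1}=\sum_{i\in[k]}c_iM_i\qquad\text{for all }\vc\in\C .
\]
Each $M_i$ is invertible, since otherwise some non-zero codeword would have
$k$ zero symbols. Put $Y_i\defeq\{0,a_iM_i^{-1}\}$ for $i\in[k]$, put
$Y_{k+1}\defeq\{a\}$, and let all other $Y_i$ be empty.

The maximum of the objective equals $2^{k+1}$ if and only if
$\sum_{i\in I}a_i=a$ holds over $\F_q$ for some $I\subseteq[k]$. Because $q$
is a prime larger than $k$, this equation holds over $\F_q$ if and only if it
holds over the integers. That is the case precisely when the sets $B_i$,
$i\in I$, partition $[u]$.

\end{document}
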